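\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A Hungarian embedding for processes of bounded variation\\ and for the Breslow estimator in the Cox model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sum of $n$ independent processes of uniformly bounded variation can be coupled with a Gaussian process, with the same mean and covariance, so that their supremum distance is of order $\log n$ and has an exponential tail. Nothing else is assumed about the summands, and the constant is universal. This extends the theorem of Koml\'os, Major and Tusn\'ady at its original rate. We deduce a strong embedding of the Breslow estimator in the Cox model, jointly with the partial likelihood estimator, with the optimal error $n^{-1}\log n$. Time dependent covariates and recurrent events are allowed. A Kiefer--Wolfowitz theorem and a simultaneous confidence band for a monotone baseline hazard follow.
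\end{abstract}

\section{Introduction}

Inference in the regression model of Cox~\cite{Cox} rests on two estimators: the maximum partial likelihood estimator of the regression coefficients and the Breslow estimator of the cumulative baseline hazard. Their joint weak convergence is classical~\cite{AG}. Weak convergence is not enough, however, when the Breslow estimator is differentiated, whether by a kernel or by taking the slope of its greatest convex minorant. The usual tool in such problems is a strong embedding, that is, a construction of the estimator and its Gaussian limit on one probability space with a bound on their distance.

For the empirical distribution function $F_n$, Koml\'os, Major and Tusn\'ady~\cite{KMT} showed that $n(F_n-F)$ can be placed within distance $O(\log n)$ of a Gaussian process, and that this order cannot be improved. Embeddings for right censored data without covariates were obtained in~\cite{BCH} and~\cite{MR}. Much of the global theory of isotonic estimators takes such an embedding as a hypothesis; see~\cite{Durot} for the $L_p$-error, \cite{DKL} for the supremum error, and~\cite{DL} for theorems of Kiefer--Wolfowitz type.

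For the Cox model the embedding has been missing. This was pointed out by Lopuha\"a and Nane~\cite{LNa,LNb}, who worked with a linear representation instead. Lopuha\"a and Musta~\cite{LM} identify the absence of an embedding, and of a Kiefer--Wolfowitz theorem, as the main obstacles in their study of smoothed isotonic estimators, and they obtain pointwise asymptotic normality by another route. Durot and Musta~\cite{DM} embed the process of uncensored observations. This approximates short increments of the Breslow estimator, up to terms that remain uncoupled.

The difficulty lies in the linear part of the estimator, which has the form
\begin{equation}\label{eq:S}
S_n(t)=\sum_{i=1}^n\{X_i(t)-\E X_i(t)\},\qquad t\in[0,\tau].
\end{equation}
Each $X_i$ has bounded variation, but it is not a function of one real observation. The construction in~\cite{KMT} splits an interval in two and uses that the halves are independent given the number of observations in each. This fails once a subject contributes to both halves, through its covariates or through a second event. General couplings for empirical processes~\cite{Kol,Rio,BM,CY,CMU} have rates that deteriorate with the entropy of the class or the dimension of the observations; the logarithmic rate is recovered in~\cite{CY} for Lipschitz classes in dimension two. For multivariate distribution functions, \cite{DMR} gives an error $n^{1/3}$ up to logarithms. Results for partial sums of vectors are surveyed in~\cite{Zai}. To our knowledge, none of these gives a logarithmic error for~\eqref{eq:S}.

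We show that bounded variation alone suffices. If the $X_i$ are independent and have variation norm at most one, then $S_n$ can be coupled with a centered Gaussian process $G_n$ with the same covariance so that, for a universal constant $C$,
\[
\p\Big(\sup_t|S_n(t)-G_n(t)|>C\{\log(n+1)+x\}\Big)\le e^{-x},\qquad x\ge0
\]
(Theorem~\ref{theo:main}). The summands need not be identically distributed, their increments may be dependent in any way, and the covariance may be degenerate. This leads to an embedding of the Breslow estimator with error $n^{-1}\log n$, which we show to be optimal (Theorem~\ref{theo:cox}).

The proof does not use quantile couplings. It replaces the summands by Gaussian ones in about $\log n$ stages, at an average cost of order one per stage. Several ingredients come from earlier work. Using the Gaussian part already constructed to absorb new summands is the idea of Zhai~\cite{Zhai}; see also~\cite{EMZ}. Bounding a transport cost by a velocity field obtained from a Stein identity follows~\cite{LNP}, and smoothing a sign by a uniform variable appears in Chatterjee's proof~\cite{Cha} of the Hungarian embedding. Halving arguments and geometric stages are standard in discrepancy theory~\cite{Mat}, where the bound $O(\log n)$ for several permutations~\cite{Boh} is a deterministic relative of our theorem. The weights in Lemma~\ref{le:dec} are modelled on Lewis' change of density~\cite{Lew}, and its triangular step is related to the Gram--Schmidt walk~\cite{BDGL}. We also rely on Nelson's hypercontractivity theorem~\cite{Nel} and on the form given in~\cite{KLS} to the theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

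Section~\ref{sec:model} describes the model and the assumptions. Section~\ref{sec:emb} contains the two embeddings. They are applied to a monotone baseline hazard in Section~\ref{sec:band}, and Section~\ref{sec:disc} discusses their scope. The proofs of the lemmas are collected in Section~\ref{sec:proofs}.

\section{The Cox regression model}\label{sec:model}

We observe $n$ independent copies $(N_i,Y_i,Z_i)$ of a triplet $(N,Y,Z)$ of processes on a finite interval $[0,\tau]$. Here $N$ counts the observed events of a subject, with $N(0)=0$, the process $Y$ indicates whether the subject is at risk, and $Z(t)\in\R^p$ is its covariate. For right censored data $(T,\Delta,Z)$, take $N(t)=\Delta\1_{\{T\le t\}}$ and $Y(t)=\1_{\{T\ge t\}}$. Put
\[
H(t)=\E N(t),\qquad \Phi(t;\beta)=\E\big[Y(t)e^{\beta^\top Z(t)}\big],
\]
and let $H_n$ and $\Phi_n$ be the corresponding sample averages. The estimator $\hat\beta_n$ maximizes the concave function
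\[
\ell_n(\beta)=\frac1n\sum_{i=1}^n\int_0^\tau\beta^\top Z_i\dd N_i-\int_0^\tau\log\Phi_n(t;\beta)\dd H_n(t),
\]
and is set to zero if there is no unique maximizer. The Breslow estimator is
\[
\Lambda_n(t)=\int_0^t\frac{\mathrm{d}H_n(u)}{\Phi_n(u;\hat\beta_n)},
\]
with the convention $1/0=0$. We make the following assumptions.
\begin{itemize}
\item[(A1)] $Y$ and $Z$ are left continuous. Their total variations, $|Z(0)|$ and $N(\tau)$ are bounded by a constant. The function $H$ is continuous.
\item[(A2)] $\inf_{t\le\tau}\E Y(t)>0$.
\item[(A3)] There is a $\beta_0$ such that $\E\int_0^\tau(Z-\bar z)\dd N=0$, where $\bar z(t)=\nabla_\beta\log\Phi(t;\beta_0)$, and such that $\I=\int_0^\tau\nabla_\beta^2\log\Phi(t;\beta_0)\dd H(t)$ is positive definite.
\end{itemize}
These are essentially the conditions under which weak convergence is proved in~\cite{LWYY}. Condition (A1) asks for bounded covariates, which is more than the moment conditions of~\cite{LM}. Condition (A2) says that observation stops while a positive fraction of the subjects is still at risk.

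Write $\Phi=\Phi(\cdot\,;\beta_0)$ and define
\[
\Lambda_0(t)=\int_0^t\frac{\mathrm{d}H}{\Phi},\qquad
M(t)=N(t)-\int_0^tYe^{\beta_0^\top Z}\dd\Lambda_0,\qquad
\mu(t)=\int_0^t\bar z\dd\Lambda_0 .
\]
We say that \emph{the Cox model holds} if $M$ is a martingale for the filtration generated by $(N,Y,Z)$. Then $\beta_0$ is the true regression coefficient and $\Lambda_0$ is the cumulative baseline hazard. Our upper bound does not need this, so it also covers proportional rates models and misspecified models. The influence functions of the two estimators are built from the centered variables
\begin{equation}\label{eq:infl}
\varphi(t)=\int_0^t\frac{\mathrm{d}M}{\Phi},\qquad U=\I^{-1}\int_0^\tau(Z-\bar z)\dd M .
\end{equation}

\section{Strong embeddings}\label{sec:emb}

\subsection{Sums of processes of bounded variation}

In this subsection, and in the proofs of its lemmas, $c$, $C$ and the constants implied by $\lesssim$ are positive and universal. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the supremum norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\preceq$ for the order on symmetric matrices. Couplings with a common marginal are glued together without further comment.

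After discretization, a path becomes an element of
\[
\V_q=\Big\{y\in\R^q:\ |y(1)|+\sum_{t=2}^q|y(t)-y(t-1)|\le1\Big\}.
\]
A symmetrization argument will reduce the problem to two statements about fixed vectors $y_1,\dots,y_m\in\V_q$. The first compares two Gaussian laws whose covariances differ by a random perturbation (Lemma~\ref{le:cov}). The second replaces the random signs in $\sum\eps_iy_i$ by normal variables (Lemma~\ref{le:signs}).

Let $V$ be the $q\times m$ matrix with columns $y_i$, and put
\[
\Sigma=VV^\top,\qquad L=\lceil\log_2(m+1)\rceil .
\]
Both statements require a decomposition of each $y_i$ into $L$ scales. Averaging over dyadic intervals will not do, since the averages need not lie in the range of $\Sigma$. We approximate $y_i$ instead by linear combinations of $y_1,\dots,y_m$ with small coefficients.

\begin{lemma}\label{le:dec}
There exist a positive definite $m\times m$ matrix $\Theta$ and, for $0\le l\le L$ and $1\le i\le m$, weights $w_{l,i}>0$, positive semidefinite matrices $Q_{l,i}$, and $m\times m$ matrices $A_l$ with rows $\alpha_{l,i}^\top$, where $A_0=0$ and $A_L=I$, with the following properties. Put
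\[
a_{l,i}=V\alpha_{l,i},\qquad r_{l,i}=y_i-a_{l,i},\qquad \Omega_l=2^{l/2}\Theta+2^{-l/2}\Theta^{-1}.
\]
\begin{itemize}
\item[(i)] $\sqrt2\,w_{l,i}\le w_{l+1,i}\le4w_{l,i}$ for $l<L$.
\item[(ii)] $\|A_l\|\lesssim1$ and $\alpha_{l,i}^\top\Omega_l\alpha_{l,i}\lesssim w_{l,i}$.
\item[(iii)] $\tr Q_{l,i}\lesssim1$ and $\|\sum_iw_{l,i}Q_{l,i}\|\lesssim1$. For each $l$, the $Q_{l,i}$ are block diagonal with a common block structure, and every block has rank at most one.
\item[(iv)] $\max_t\sum_iz_ir_{l,i}(t)^2\lesssim\|\sum_iz_iQ_{l,i}\|$ for all $z_1,\dots,z_m\ge0$.
\end{itemize}
\end{lemma}

The matrices $\Omega_l$ express that different scales use almost orthogonal directions of $\R^m$. The matrices $Q_{l,i}$ allow the bounds on the residuals $r_{l,i}$ to be passed on to subsamples. The decomposition yields the two statements announced above.

\begin{lemma}\label{le:cov}
Let $m$ be even, let $\eps_1,\eps_3,\dots,\eps_{m-1}$ be independent symmetric signs, and let $\eps_{2i}=-\eps_{2i-1}$. There are random vectors $G$ and $G^*$ whose conditional laws given the signs are $N(0,\sum_i(1+\eps_i)y_iy_i^\top)$ and $N(0,\Sigma)$, such that
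\[
\max_t\E\exp\{c|G(t)-G^*(t)|\}\le(m+1)^C .
\]
\end{lemma}

\begin{lemma}\label{le:signs}
Independent symmetric signs $\eps_1,\dots,\eps_m$ can be coupled with $G\sim N(0,\Sigma)$ so that
\[
\max_t\E\exp\Big\{c\Big|\sum_i\eps_iy_i(t)-G(t)\Big|\Big\}\le(m+1)^C .
\]
\end{lemma}

We can now prove the main result. For a c\`adl\`ag function $f$, let $v_f(t)$ be the sum of $|f(0)|$ and the total variation of $f$ on $[0,t]$.

\begin{theo}\label{theo:main}
There is a universal constant $C$ with the following property. Let $X_1,\dots,X_n$ be independent c\`adl\`ag processes on $[0,\tau]$ with $v_{X_i}(\tau)\le1$ almost surely, and let $S_n$ be given by~\eqref{eq:S}. Then $X_1,\dots,X_n$ can be constructed together with a centered c\`adl\`ag Gaussian process $G_n$, with the same covariance as $S_n$, so that
\[
\E\exp\{|S_n-G_n|_\infty/C\}\le n+1 .
\]
In particular, $\p(|S_n-G_n|_\infty>C\{\log(n+1)+x\})\le e^{-x}$ for all $x\ge0$.
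\end{theo}

\begin{proof}
For a random vector or process $D$, consider the Orlicz norm
\[
\|D\|_*=\inf\{s>0:\E\exp(|D|_\infty/s)\le n+1\}.
\]
By Jensen's inequality, $\E\exp(c|D|_\infty)\le(n+1)^u$ with $u\ge1$ implies $\|D\|_*\le u/c$. Hence, if $q\le n+1$ and $m\le2^kn$, the coupling errors in Lemmas~\ref{le:cov} and~\ref{le:signs} have norm $\lesssim1+k$.

\emph{Step 1: discretization.} Let $h(t)=\sum_i\E v_{X_i}(t)\le n$. The increments of $G_n$ must have variance at most $|h(t)-h(s)|$. By Dudley's entropy bound, $G_n$ has a version that is uniformly continuous for this pseudometric, and hence c\`adl\`ag. The points $\inf\{t:h(t)\ge k\}$, for integers $0\le k\le h(\tau)$, are the left endpoints of $q\le n+1$ intervals that partition $[0,\tau]$. On each of them $h$ increases by at most one.

On such an interval the oscillation of $S_n$ is at most one plus a sum of independent $[0,1]$-valued variables with total mean at most one. The oscillation of $G_n$ has bounded mean, by Dudley's bound, and Gaussian tails, by Borell's inequality. Both have a bounded exponential moment, so their maxima over the intervals have norm $\lesssim1$. It therefore suffices to couple $S_n$ and $G_n$ at the $q$ left endpoints.

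From now on $X_i\in\V_q$. We may also assume that $X_i$ takes finitely many values. Indeed, $\V_q$ is compact, and the asserted inequality passes to weak limits of couplings.

\emph{Step 2: empirical covariances.} Let $y_1,\dots,y_m$ be independent, finitely valued random elements of $\V_q$, with $m\le2^kn$, and let $\hat\Sigma=\sum_iy_iy_i^\top$. We claim that there are $G^{(0)}$, with conditional law $N(0,\hat\Sigma)$ given the $y_i$, and $G^{(\infty)}\sim N(0,\E\hat\Sigma)$, independent of the $y_i$, such that
\begin{equation}\label{eq:step2}
\|G^{(0)}-G^{(\infty)}\|_*\lesssim1+k .
\end{equation}
Extend $(y_1,\dots,y_m)$ to a sequence of independent copies, and let $\hat\Sigma_j$ be the average of the first $2^j$ copies of $\hat\Sigma$. Pair each vector in the first $2^j$ copies with its counterpart in the next $2^j$ copies, and list each pair in random order. Given the list, the orders are independent symmetric signs, and $2^{j+1}\hat\Sigma_j$ and $2^{j+1}\hat\Sigma_{j+1}$ are the two covariances in Lemma~\ref{le:cov}.

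Conditionally on all copies, we can thus construct a Markov chain $G^{(j)}\sim N(0,\hat\Sigma_j)$ such that, unconditionally,
\[
\|G^{(j)}-G^{(j+1)}\|_*\lesssim2^{-j/2}(1+k+j).
\]
The chain converges almost surely. By the law of large numbers, the conditional law of its limit is $N(0,\E\hat\Sigma)$. This proves~\eqref{eq:step2}.

\emph{Step 3: doubling the sample.} Let $\Sigma_0$ be the covariance of $S_n$ and let $S^{(k)}$ be a sum of $2^k$ independent copies of $S_n$. Pair each of the $2^kn$ summands $X$ in $S^{(k)}$ with an independent copy $X^*$, and put $y=(X-X^*)/2\in\V_q$. Exchanging the members of each pair at random shows that
\[
2^{-k}S^{(k)}\overset{d}{=}2^{-k-1}S^{(k+1)}+2^{-k}\sum_i\eps_iy_i ,
\]
where $S^{(k+1)}$ is formed from all the pairs and the signs are independent of the pairs.

Apply Lemma~\ref{le:signs} conditionally on the pairs, and then~\eqref{eq:step2}. This replaces $\sum_i\eps_iy_i$ by an $N(0,2^{k-1}\Sigma_0)$ vector that is independent of the pairs, with an error of norm $\lesssim1+k$. Consequently, if $\nu_k$ is the convolution of the law of $2^{-k}S^{(k)}$ with $N(0,(1-2^{-k})\Sigma_0)$, then $\nu_k$ and $\nu_{k+1}$ can be coupled with an error of norm $\lesssim2^{-k}(1+k)$. These bounds are summable, $\nu_0$ is the law of $S_n$, and $\nu_k$ converges weakly to $N(0,\Sigma_0)$. Gluing the couplings completes the proof.
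\end{proof}

\begin{re}\label{re:vector}
For $X_i(t)=\1_{\{T_i\le t\}}$ we recover the theorem of~\cite{KMT}, so the order $\log n$ is sharp. The theorem extends to $\R^d$-valued processes whose coordinates satisfy its hypothesis, with $C$ replaced by $2dC$: place the coordinates one after another on the time axis. For example, the $d$ marginal empirical processes of a sample from any distribution on $\R^d$ can be embedded jointly at the rate of~\cite{KMT}.
\end{re}

\subsection{The Breslow estimator}

In the statements about the Cox model, constants may depend on the law of $(N,Y,Z)$, but not on $n$ or $x$. Let $\varphi_i$ and $U_i$ be the copies of~\eqref{eq:infl} for subject $i$, and put
\[
\rho_n=\rho_n(x)=\frac{\log n+x}{n},\qquad n\ge2,\quad x\ge0 .
\]
We need the usual linearization (compare~\cite{LNa}) with an exponential bound on the remainder.

\begin{lemma}\label{le:lin}
Suppose that (A1)--(A3) hold. If $\rho_n\le c$, then with probability at least $1-Ce^{-x}$,
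\[
\Big|\hat\beta_n-\beta_0-\frac1n\sum_iU_i\Big|
+\Big|\Lambda_n-\Lambda_0-\frac1n\sum_i(\varphi_i-\mu^\top U_i)\Big|_\infty\le C\rho_n
\]
and $|\Phi_n(\cdot\,;\hat\beta_n)-\Phi|_\infty\le C\rho_n^{1/2}$.
\end{lemma}

Let $(B,\xi)$ be centered Gaussian with the covariance of $(\varphi,U)$. If the Cox model holds, computing predictable covariations shows that $B$ has independent increments with variance function $\int_0^t\mathrm{d}\Lambda_0/\Phi$, and that $\xi\sim N(0,\I^{-1})$ is independent of $B$.

\begin{theo}\label{theo:cox}
Suppose that (A1)--(A3) hold. For each $n\ge2$, the sample can be constructed together with a copy of $(B,\xi)$ so that, for all $x\ge0$ with $\rho_n(x)\le c$,
\[
\p\Big(\big|\hat\beta_n-\beta_0-n^{-1/2}\xi\big|
+\big|\Lambda_n-\Lambda_0-n^{-1/2}(B-\mu^\top\xi)\big|_\infty>C\,\frac{\log n+x}{n}\Big)\le Ce^{-x}.
\]
If the Cox model holds, there is a $c_0>0$ such that, for every sequence of couplings,
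\[
\p\Big(\big|\Lambda_n-\Lambda_0-n^{-1/2}(B-\mu^\top\xi)\big|_\infty\ge c_0\,\frac{\log n}{n}\Big)\to1 .
\]
\end{theo}

\begin{proof}
By (A1) and (A2), $\Phi$ is bounded away from zero and infinity, and $\bar z$, $\mu$, $U$ and $v_\varphi(\tau)$ are bounded. The first statement follows from Lemma~\ref{le:lin} and Remark~\ref{re:vector}, applied to a constant multiple of $t\mapsto(\varphi_i(t),U_i)$.

For the second, let $\eta=2c_0n^{-1}\log n$, and take $\lfloor\Lambda_0(\tau)/\eta\rfloor$ disjoint intervals on each of which $\Lambda_0$ increases by $\eta$. The increments of $n^{-1/2}B$ over these intervals are independent and normal, with variance at least $\eta/(n|\Phi|_\infty)$. If $c_0$ is small and $n$ is large, each is below $-3\eta$ with probability at least $n^{-1/2}$. The increments of $n^{-1/2}\mu^\top\xi$ are uniformly $o_p(\eta)$. Hence, with probability tending to one, $\Lambda_0+n^{-1/2}(B-\mu^\top\xi)$ decreases by at least $\eta$ over one of the intervals. It is then at distance at least $\eta/2$ from every nondecreasing function, and in particular from $\Lambda_n$.
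\end{proof}

\section{Confidence bands for a monotone baseline hazard}\label{sec:band}

In this section we assume (A1)--(A3), and that $\Lambda_0$ has a bounded density $\lambda_0$ with $\lambda_0(t)-\lambda_0(s)\ge\kappa(t-s)$ for some $\kappa>0$ and all $s\le t$. Let $\tilde\Lambda_n$ be the greatest convex minorant of $\Lambda_n$ on $[0,\tau]$. As in~\cite{DL}, an embedding gives a Kiefer--Wolfowitz theorem.

\begin{cor}\label{cor:KW}
If $\rho_n\le c$, then $|\tilde\Lambda_n-\Lambda_n|_\infty\le C\rho_n^{2/3}$ with probability at least $1-Ce^{-x}$.
\end{cor}

\begin{proof}
The increment of $B-\mu^\top\xi$ between $s$ and $t$ has variance at most $C|t-s|$. Use a union bound over the pairs of points in a grid of mesh $\tau/n$, the inequalities of Dudley and Borell between grid points, and Theorem~\ref{theo:cox}. With the stated probability, all increments of $\Lambda_n-\Lambda_0$ are then bounded by $C\{(|t-s|\rho_n)^{1/2}+\rho_n\}$. On this event, for all $s$ and $t$,
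\[
\Lambda_n(s)-\Lambda_n(t)-\lambda_0(t)(s-t)\ge\frac\kappa2(s-t)^2-C\{(|t-s|\rho_n)^{1/2}+\rho_n\}\ge-C'\rho_n^{2/3}.
\]
So $\Lambda_n$ has an affine minorant whose value at $t$ is $\Lambda_n(t)-C'\rho_n^{2/3}$.
\end{proof}

Let $k$ be a continuously differentiable symmetric probability density with support $[-1,1]$, and let $k_b(u)=k(u/b)/b$. The smoothed Grenander-type estimator studied in~\cite{LM} is
\[
\tilde\lambda_n^{SG}(t)=\int k_b(t-u)\dd\tilde\Lambda_n(u).
\]
Fix $0<t_1<t_2<\tau$ and $\gamma\in(0,1)$, and put $\hat\sigma_n^2(t)=\tilde\lambda_n^{SG}(t)/\Phi_n(t;\hat\beta_n)$. For a standard Brownian motion $W$, let $z_n$ be the $(1-\gamma)$-quantile of
\[
T_b=\sup_{t_1\le t\le t_2}\Big|\sqrt b\int k_b(t-u)\dd W(u)\Big| ,
\]
whose law involves no unknown parameters.

\begin{cor}\label{cor:band}
Suppose in addition that the Cox model holds, that $\lambda_0$ is twice continuously differentiable, and that $\Phi$ is Lipschitz. Let $b=n^{-a}$ with $1/5<a<1/3$. Then, for some $\epsilon>0$,
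\[
\p\Big(|\tilde\lambda_n^{SG}(t)-\lambda_0(t)|\le\frac{z_n\hat\sigma_n(t)}{\sqrt{nb}}\text{ for all }t\in[t_1,t_2]\Big)=1-\gamma+O(n^{-\epsilon}).
\]
\end{cor}

\begin{proof}
Write $B(t)=\int_0^t\sigma\dd W$, where $\sigma^2=\lambda_0/\Phi$. The following bounds hold uniformly on $[t_1,t_2]$, outside an event of probability $O(1/n)$. Integration by parts, Theorem~\ref{theo:cox} and Corollary~\ref{cor:KW} give
\[
\sqrt{nb}\,\{\tilde\lambda_n^{SG}(t)-\lambda_0(t)\}=\sqrt b\int k_b(t-u)\sigma(u)\dd W(u)
+O\Big(\sqrt{nb^5}+\frac{(\log n)^{2/3}}{(nb^3)^{1/6}}+\sqrt{b\log n}\Big).
\]
Near $[t_1,t_2]$ the function $\sigma$ is Lipschitz and bounded away from zero. By another integration by parts and the modulus of continuity of $W$, replacing $\sigma(u)$ by $\sigma(t)$ costs $O(b\sqrt{\log n})$. The display and Lemma~\ref{le:lin} also show that $\hat\sigma_n/\sigma-1$ is bounded by a negative power of $n$. Hence the studentized supremum differs from $T_b$ by $O(n^{-2\epsilon})$, for some $\epsilon>0$.

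For a separable centered Gaussian process with unit variance, whose absolute supremum $T$ is finite, Corollary~2.1 in~\cite{CCK} states that $\sup_z\p(|T-z|\le u)\le4u(\E T+1)$. The process defining $T_b$ has constant variance $\int k^2$, and $\E T_b=O(\sqrt{\log n})$. The result follows.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{theo:cox} shows that covariates, estimated regression coefficients and recurrent events cost nothing in the order of the Gaussian approximation. The coupling is not specific to the Cox model. Any estimator with influence functions of uniformly bounded variation, and with a remainder as in Lemma~\ref{le:lin}, has an embedding at the same rate. Since Theorem~\ref{theo:main} puts no restriction on the dependence within a summand, a summand may also represent a cluster of boundedly many subjects.

The results have limitations. The constants produced by the proof are too large for numerical use, and the coupling is constructed separately for each $n$. In the Cox model we have not treated unbounded covariates, or a partial likelihood that uses observations up to a time at which the risk set vanishes.

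\section{Proofs}\label{sec:proofs}

For a square matrix $A$, let $|A|=(A^\top A)^{1/2}$. We first construct one scale of the decomposition, with the weights given.

\begin{lemma}\label{le:one}
Fix an integer $d\ge1$. For $w\in(0,\infty)^m$ with $\sum_iw_i\le d$, there are an $m\times m$ matrix $A$ with rows $\alpha_i^\top$ and positive semidefinite matrices $Q_i$, all continuous in $w$, such that
\[
\|A\|\lesssim1,\qquad\tr|A|\lesssim d,\qquad\Big\|\sum_iw_iQ_i\Big\|\lesssim1,\qquad\sum_iw_i\tr Q_i\lesssim d .
\]
The $Q_i$ have the block structure described in Lemma~\ref{le:dec}(iii), and the residuals $r_i=y_i-V\alpha_i$ satisfy Lemma~\ref{le:dec}(iv).
\end{lemma}

\begin{proof}
Extend $y_i$ to $[0,q]$ by linear interpolation, with $y_i(0)=0$. Put $f(t)=(y_1(t),\dots,y_m(t))^\top$ and $D_w=\diag(\sqrt{w_i})$. The function $t/q+\sum_iw_iv_{y_i}(t)$ is continuous, strictly increasing and at most $1+d$. Choose $0=t_0<\dots<t_d=q$ so that its $d$ increments are equal. These points depend continuously on $w$. If $v_{i,k}\le1$ is the variation of $y_i$ on $[t_{k-1},t_k]$, then $\sum_iw_iv_{i,k}\le2$. Therefore
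\begin{equation}\label{eq:cell}
|D_w\{f(t)-f(t_k)\}|^2\le2,\qquad t\in[t_{k-1},t_k].
\end{equation}

Let $F$ be the $m\times d$ matrix with columns $D_wf(t_k)$. Let $E$ be the $d\times d$ differencing matrix, so that $\det E=1$ and $FE$ has columns $D_w\{f(t_k)-f(t_{k-1})\}$. By Hadamard's inequality and~\eqref{eq:cell},
\[
\det(I+FF^\top)=\det(I+F^\top F)=\det\{E^\top E+(FE)^\top FE\}\le4^d .
\]
Take independent $u_i$, uniform on $[1,2]$, and order the indices by increasing $\bar w_i=u_iw_i$. In this order, let $I+FF^\top=TT^\top$ be the Cholesky factorization, and put $K=I-T^{-1}$. Then $\|T^{-1}\|\le1$, $\|T^{-1}F\|\le1$ and $\|K\|\le2$. Since $\|T^{-1}\|_F^2\le m$,
\[
\|K\|_F^2\le2\tr K=2\sum_i(1-T_{ii}^{-1})\le2\sum_i\log T_{ii}\le d\log4 .
\]

Let $\Psi=D_w^{-1}KD_w$. Because $K$ is lower triangular,
\[
\Psi_{ij}=(u_i/u_j)^{1/2}K_{ij}\exp\{-|\log\bar w_i-\log\bar w_j|/2\}.
\]
The last factor is a positive semidefinite matrix with unit diagonal. By Schur's theorem, entrywise multiplication by it does not increase the operator norm. Moreover, $D_w(I-\Psi)=T^{-1}D_w$. Together with~\eqref{eq:cell}, this gives
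\[
\|\Psi\|+\|D_w\Psi D_w^{-1}\|\lesssim1,\quad
\|\Psi\|_F^2+\|D_w\Psi D_w^{-1}\|_F^2\lesssim d,\quad
\sup_t|D_w(I-\Psi)f(t)|\lesssim1 .
\]
By convexity, the same bounds hold for the expectation $\bar\Psi$ of $\Psi$ over the $u_i$. It is continuous in $w$, since this is true of the probability of each order and of $\Psi$ for each fixed order.

Set $A=\bar\Psi^2$. Then $\|A\|\lesssim1$ and $\tr|A|\le\|\bar\Psi\|_F^2\lesssim d$. Using $I-A=(I+\bar\Psi)(I-\bar\Psi)$, we also obtain
\begin{equation}\label{eq:A}
\|D_wAD_w^{-1}\|\lesssim1,\qquad\|D_wAD_w^{-1}\|_F^2\lesssim d,\qquad\sup_t\sum_iw_ir_i(t)^2\lesssim1 .
\end{equation}
Define
\[
Q_i=(D_w^{-1}\alpha_i)(D_w^{-1}\alpha_i)^\top\oplus\diag\big(r_i(t_k)^2+v_{i,k}:1\le k\le d\big).
\]
The two bounds on the $Q_i$ follow from~\eqref{eq:A} and $\sum_iw_iv_{i,k}\le2$. For $t\in[t_{k-1},t_k]$,
\[
r_i(t)=r_i(t_k)+\{y_i(t)-y_i(t_k)\}-(D_w^{-1}\alpha_i)^\top D_w\{f(t)-f(t_k)\}.
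\]
Squaring, summing against $z_i$ and using~\eqref{eq:cell} gives property~(iv).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:dec}]
We find the weights as a fixed point. Let $\mathcal W$ be the compact convex set of arrays $(w_{l,i})$ with $w_{l,i}\ge2^{l-1}/m$ and $\sum_iw_{l,i}\le2^l$. For $w\in\mathcal W$ and $0<l<L$, take $A_l$ and $Q_{l,i}$ from Lemma~\ref{le:one} with $d=2^l$. Put $A_0=0$, $Q_{0,i}=1$, $A_L=I$ and $Q_{L,i}=0$; these also satisfy the conclusions of that lemma. Let
\[
\Theta=\sum_{k=0}^L2^{-k/2}|A_k|\succeq2^{-L/2}I .
\]
From $\tr(|A_l|^2|A_k|)\lesssim\min(2^l,2^k)$ we get $\tr(|A_l|^2\Theta)\lesssim2^{l/2}$. From $\Theta\succeq2^{-l/2}|A_l|$ we get $|A_l|^{1/2}\Theta^{-1}|A_l|^{1/2}\preceq2^{l/2}I$, and hence $\tr(|A_l|^2\Theta^{-1})\le2^{l/2}\tr|A_l|\lesssim2^{3l/2}$. It follows that the continuous functions
\[
s_{l,i}(w)=\alpha_{l,i}^\top\Omega_l\alpha_{l,i}+w_{l,i}\tr Q_{l,i}
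\]
satisfy $\sum_is_{l,i}(w)\lesssim2^l$.

Let $\psi(j)=2^{j/2}$ for $j\ge0$ and $\psi(j)=4^j$ for $j<0$. Since $\sum_j2^{-j}\psi(j)<\infty$, for a small universal $c$ the map
\[
w\mapsto\Big(\frac{2^{l-1}}m+c\sum_{k=0}^L\psi(l-k)s_{k,i}(w)\Big)_{l,i}
\]
sends $\mathcal W$ into itself. By Brouwer's theorem it has a fixed point. There, (i) holds because $\psi(j+1)/\psi(j)\in[\sqrt2,4]$. The inequality $s_{l,i}\le w_{l,i}/c$ gives the bounds in (ii) and (iii) that are not already in Lemma~\ref{le:one}.
\end{proof}

We record some consequences. Put $d_{l,i}=a_{l+1,i}-a_{l,i}=r_{l,i}-r_{l+1,i}$. Since $\Omega_l\succeq2I$, Lemma~\ref{le:dec} implies, for every $t$,
\begin{equation}\label{eq:cons}
|\alpha_{l,i}|^2\lesssim w_{l,i},\qquad|d_{l,i}(t)|\lesssim1,\qquad\sum_iw_{l,i}\{r_{l,i}(t)^2+d_{l,i}(t)^2\}\lesssim1 .
\end{equation}
The $\Omega_l$ commute, and $\Omega_l\preceq\sqrt2\,\Omega_{l+1}$. Checking each eigenvalue of $\Theta$ shows that
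\begin{equation}\label{eq:Omega}
\Big\|\sum_l\Omega_l^{-1/2}\Big\|\lesssim1,\qquad\|\Omega_l^{-1/2}\Omega_k^{-1/2}\|\le2^{-|l-k|/4}.
\end{equation}
We also use two elementary inequalities. If $g$ is a standard normal vector and $\zeta$ has independent centered coordinates in $[-1,1]$, then
\begin{align}
\E\exp(g^\top Kg-\tr K)&\le\exp(2\|K\|_F^2)&&\text{if }\|K\|\le1/4,\label{eq:chaos}\\
\E\exp(|K\zeta|^2/4)&\le\exp(\|K\|_F^2/2)&&\text{if }\|K\|\le1.\label{eq:norm}
\end{align}
The first follows by diagonalizing the symmetric part of $K$. In the second, the left side equals $\E\exp(g^\top K\zeta/\sqrt2)$. By Hoeffding's lemma this is at most $\E\exp(|K^\top g|^2/4)=\det(I-KK^\top/2)^{-1/2}$.

\begin{proof}[Proof of Lemma~\ref{le:cov}]
Let $\bar A_l=(A_l+A_{l+1})/2$, with rows $\bar\alpha_{l,i}^\top$, and put $R=\sum_i\eps_i\sum_{l<L}d_{l,i}\bar\alpha_{l,i}^\top$. Telescoping $a_{l,i}a_{l,i}^\top$ over $l$ gives $\sum_i\eps_iy_iy_i^\top=RV^\top+VR^\top$. Therefore
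\[
(V+R)(V+R)^\top=\sum_i(1+\eps_i)y_iy_i^\top+RR^\top .
\]
Given the signs, we can thus construct $G$ with the required law, and standard normal vectors $g$ and $g^*$, so that $G+Rg^*=(V+R)g$. Take $G^*=Vg$. If $R_t$ is row $t$ of $R$, the Cauchy--Schwarz inequality gives
\[
\E\exp\{c|G(t)-G^*(t)|\}\le2\E\exp(2c^2|R_t|^2).
\]
Now $R_t=\eps^\top\sum_lK_l$, where $K_l=\diag(d_{l,i}(t))\bar A_l$. By~\eqref{eq:norm}, applied to the $m/2$ independent signs, it suffices to show that $\|\sum_lK_l\|\lesssim1$ and $\|\sum_lK_l\|_F^2\lesssim L$.

By Lemma~\ref{le:dec} and~\eqref{eq:cons}, $\|K_l\Omega_l^{1/2}\|_F^2\lesssim\sum_iw_{l,i}d_{l,i}(t)^2\lesssim1$. Hence, by~\eqref{eq:Omega}, the trace norm of $K_lK_k^\top$ is $\lesssim2^{-|l-k|/4}$. This proves the Frobenius bound. For $k\le l$, \eqref{eq:cons} and the growth of the weights give
\[
\|K_l^\top K_k\|\le\|\bar A_l^\top\diag(d_{k,i}(t))\|\,\|\diag(d_{l,i}(t))\bar A_k\|_F
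\lesssim\Big(\sum_iw_{k,i}d_{l,i}(t)^2\Big)^{1/2}\lesssim2^{-(l-k)/4}.
\]
Both $\|K_lK_k^\top\|$ and $\|K_l^\top K_k\|$ thus decay geometrically in $|l-k|$. The Cotlar--Stein lemma gives $\|\sum_lK_l\|\lesssim1$.
\end{proof}

The proof of Lemma~\ref{le:signs} proceeds through subsamples of increasing size. To select them we use the following theorem of Kyng, Luh and Song~\cite[Theorem~1.4]{KLS}. If $u_k$ are finitely many vectors and $\chi_k$ are independent, finitely valued real random variables, then there is an outcome for which
\begin{equation}\label{eq:KLS}
\Big\|\sum_k(\chi_k-\E\chi_k)u_ku_k^\top\Big\|\le4\Big\|\sum_k\mathrm{Var}(\chi_k)\,|u_k|^2u_ku_k^\top\Big\|^{1/2}.
\end{equation}

\begin{lemma}\label{le:round}
Let $F_k$ be finitely many positive semidefinite matrices with a common block diagonal structure, blocks of rank at most one, and $\tr F_k\le\epsilon$. For any $\pi_k\in[0,1]$ there are integers $n_k\ge0$ such that
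\[
\Big\|\sum_k(n_k-\pi_k)F_k\Big\|\le4\sqrt\epsilon\,\Big\|\sum_k\pi_kF_k\Big\|^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $F_k=\bigoplus_{b=1}^hu_{k,b}u_{k,b}^\top$. For $s\in\{-1,1\}^h$, let $u_k^s=\bigoplus_bs_bu_{k,b}$. The matrix $u_k^s(u_k^s)^\top$ has block diagonal part $F_k$, and its average over $s$ equals $F_k$. Apply~\eqref{eq:KLS} to the vectors $u_k^s$, with Bernoulli variables $\chi_k^s$ of mean $2^{-h}\pi_k$, and put $n_k=\sum_s\chi_k^s$. Taking the block diagonal part does not increase the operator norm.
\end{proof}

Let $\delta\in(0,1/2)$ be a universal constant, to be fixed in the next lemma. For $0\le j\le L$, stage $j$ has sampling rate $\pi_j=2^{j-L}$. Let $l(i,j)$ be the largest $l$ with $w_{l,i}\le\delta\pi_j$, or zero if there is none. At stage $j$ we truncate $y_i$ at this scale, and we write
\[
a_i^j=a_{l(i,j),i},\qquad r_i^j=y_i-a_i^j,\qquad R_j=\sum_{i=1}^mr_i^j(r_i^j)^\top .
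\]

\begin{lemma}\label{le:select}
If $\delta$ is small enough, there are sets $\B_0,\dots,\B_L\subset\{1,\dots,m\}$, with $\B_L=\{1,\dots,m\}$, that have the following properties. Put
\[
E_j=\pi_jR_j+\sum_{i\in\B_j}r_i^j(r_i^j)^\top,\qquad
\omega_j(t)=\sum_{i\in\B_j}\sum_{l\le l(i,j)}\min(1,w_{l,i}/\pi_j)^{3/2}\,r_{l,i}(t)^2 .
\]
Then, for all $j$, $l$ and $t$:
\begin{itemize}
\item[(i)] $\|\sum\alpha_{l,i}\alpha_{l,i}^\top\|\lesssim\pi_j$ and $\sum w_{l,i}r_{l,i}(t)^2\lesssim\pi_j$, where the sums run over the $i\in\B_j$ with $w_{l,i}\le\delta\pi_j$;
\item[(ii)] $\sum_{i\in\B_j}a_i^j(a_i^j)^\top\preceq3\pi_j(\Sigma+R_j)$ and $\pi_j\Sigma\preceq8\delta^{-1}\big(\sum_{i\in\B_j}y_iy_i^\top+E_j\big)$;
\item[(iii)] $\sum_j\omega_j(t)\lesssim L$ and $\sum_jE_j(t,t)\lesssim L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma_j=\Sigma+R_j$ and $\tilde a_i^j=\Gamma_j^{-1/2}a_i^j$, with the inverse taken on the range. Then $\sum_i\tilde a_i^j(\tilde a_i^j)^\top\preceq2I$. Since $\Gamma_j\succeq VV^\top$ and $A_0=0$, we also have $|\tilde a_i^j|^2\le|\alpha_{l(i,j),i}|^2\lesssim\delta\pi_j$.

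To the pair $(i,j)$ we attach a block diagonal matrix $F_{i,j}$, whose only nonzero blocks are the following:
\begin{itemize}
\item[(a)] in position $(\mathrm a,j,l)$, for each $l$ with $w_{l,i}\le\delta\pi_j$, the matrix $\pi_j^{-1}(\alpha_{l,i}\alpha_{l,i}^\top\oplus w_{l,i}Q_{l,i})$;
\item[(b)] in position $(\mathrm b,j)$, the matrix $\pi_j^{-1}\tilde a_i^j(\tilde a_i^j)^\top$;
\item[(c)] in position $(\mathrm c,i,j)$, the number $\delta$;
\item[(d)] in position $(\mathrm d,l)$, for each $l\le l(i,j)$, the matrix $\delta\min(1,w_{l,i}/\pi_j)^{3/2}Q_{l,i}$.
\end{itemize}
The positions in (d) are shared by all stages. The geometric growth of the weights gives $\tr F_{i,j}\lesssim\delta$. Lemma~\ref{le:dec}, with the inequality $\sum_j\pi_j\min(1,w/\pi_j)^{3/2}\lesssim w$, gives $\|\sum_{i,j}\pi_jF_{i,j}\|\lesssim1$. The constants in these two bounds do not depend on $\delta$.

Apply Lemma~\ref{le:round} to the pairs with $j<L$, and put $n_{i,L}=1$. For a small universal $\delta$, which is now fixed, we obtain integers $n_{i,j}\ge0$ with
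\[
\Big\|\sum_{i,j}(n_{i,j}-\pi_j)F_{i,j}\Big\|\le\frac14 .
\]
Let $\B_j=\{i:n_{i,j}\ge1\}$. Together with Lemma~\ref{le:dec}(iv), the blocks (a) give (i), and the blocks (d) give the first part of (iii). The blocks (c) give $n_{i,j}\le1/\delta$.

The blocks (b) give the first part of (ii). Since $\sum_ia_i^j(a_i^j)^\top\succeq\Sigma/2-R_j$, they also give
\[
\frac{\pi_j}4(\Sigma-5R_j)\preceq\sum_in_{i,j}a_i^j(a_i^j)^\top\preceq\frac2\delta\sum_{i\in\B_j}\{y_iy_i^\top+r_i^j(r_i^j)^\top\},
\]
which implies the second part of (ii).

Finally, $r_i^j=0$ if $l(i,j)=L$, whereas $l(i,j)=l<L$ implies $\pi_j<4w_{l,i}/\delta$. Therefore $\sum_{i\in\B_j}r_i^j(t)^2\lesssim\omega_j(t)$, and by~\eqref{eq:cons},
\[
\sum_j\pi_jR_j(t,t)\lesssim\sum_{l<L}\sum_iw_{l,i}r_{l,i}(t)^2\lesssim L .
\]
This proves the second part of (iii).
\end{proof}

Put $\eta=\delta/400$. The next lemma carries out one replacement in the presence of an independent Gaussian term. It matters that the multipliers have vanishing third moment. This produces the power $3/2$ in $\omega_j$, which makes the costs of the stages add up to $O(L)$.

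\begin{lemma}\label{le:stage}
Fix $j$ and $\J\subset\B_j$. Let $\zeta_i$, $i\in\J$, be independent with a common symmetric law on $[-h,h]$, where $h\in\{1,2\}$. Suppose that this law has variance $\sigma^2$ and dominates $\eta/4$ times Lebesgue measure on $[-h,h]$. Let $g$ be an independent standard normal vector in $\R^m$. Then $\sum_{i\in\J}\zeta_ia_i^j+\sqrt{\eta\pi_j}\,Vg$ can be coupled with a centered normal vector with the same covariance, so that their difference $e$ satisfies
\[
\E\exp\{\theta e(t)\}\le\exp\{C\omega_j(t)\}\qquad\text{for all $t$ and all }|\theta|\le c .
\]
\end{lemma}

\begin{proof}
Write $\pi=\pi_j$, $a_i=a_i^j$ and $l_i=l(i,j)$. All sums over $i$ run over $\J$.

\emph{Step 1: an interpolation and its velocity.} Let $\zeta$ have the common law. The functional $\phi\mapsto\E\zeta\phi(\zeta)-\sigma^2\E\phi'(\zeta)$ vanishes on polynomials of degree at most two. By Taylor's formula it equals $\int_{-h}^h\phi''(z)\chi(z)\dd z$, where
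\[
\chi(z)=\E\zeta(\zeta-z)_+-\sigma^2\p(\zeta>z),\qquad|\chi|\le12,\qquad\int_{-h}^h\chi(z)\dd z=0 .
\]
Let $\psi$ be the density of $\chi(z)\dd z$ with respect to the law of $\zeta$. Then $|\psi|\le48/\eta$, $\E\psi(\zeta)=0$, and
\begin{equation}\label{eq:stein}
\E\zeta\phi(\zeta)-\sigma^2\E\phi'(\zeta)=\E\psi(\zeta)\phi''(\zeta).
\end{equation}
With further independent standard normal variables $g_i^*$, put
\[
T_s=\sum_i\big(s\zeta_i+\sigma\sqrt{1-s^2}\,g_i^*\big)a_i+\sqrt{\eta\pi}\,Vg,\qquad0\le s\le1 .
\]
Let $f$ be smooth with compact support, and let $\partial_a$ denote the derivative in direction $a$. Gaussian integration by parts in $g_i^*$, followed by~\eqref{eq:stein}, gives
\[
\frac{\mathrm d}{\mathrm ds}\E f(T_s)=\sum_i\E\big[\zeta_i\partial_{a_i}f(T_s)-s\sigma^2\partial_{a_i}^2f(T_s)\big]=s^2\sum_i\E\big[\psi(\zeta_i)\partial_{a_i}^3f(T_s)\big].
\]
Since $a_{0,i}=0$, we have
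\[
\partial_{a_i}^3=\sum_{l<l_i}\partial_{d_{l,i}}\big(\partial_{a_{l,i}}^2+\partial_{a_{l,i}}\partial_{a_{l+1,i}}+\partial_{a_{l+1,i}}^2\big).
\]
As $a_{l,i}=V\alpha_{l,i}$, the second order derivatives in parentheses can be removed by two integrations by parts in $g$. For $z\in\R^\J$, define
\[
K_t(z)=\frac1\pi\sum_iz_i\sum_{l<l_i}d_{l,i}(t)\big(\alpha_{l,i}\alpha_{l,i}^\top+\alpha_{l,i}\alpha_{l+1,i}^\top+\alpha_{l+1,i}\alpha_{l+1,i}^\top\big).
\]
With $\Psi=(\psi(\zeta_i))_{i\in\J}$, we obtain
\begin{equation}\label{eq:cont}
\frac{\mathrm d}{\mathrm ds}\E f(T_s)=\E\big[v_s^\top\nabla f(T_s)\big],\qquad
v_s(t)=\frac{s^2}\eta\big\{g^\top K_t(\Psi)g-\tr K_t(\Psi)\big\}.
\end{equation}

Thus the laws of $T_s$ form a weakly continuous solution of the continuity equation, with the square integrable velocity field $\E[v_s\mid T_s=\cdot\,]$. By the superposition principle~\cite[Theorem~8.2.1]{AGS}, such a solution consists of the marginal laws of a random absolutely continuous path that follows the velocity field. Let $e$ be the difference of the endpoints of this path. Jensen's inequality, applied in $s$ and to the conditional expectation, gives
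\begin{equation}\label{eq:jensen}
\E\exp\{\theta e(t)\}\le\int_0^1\E\exp\{\theta v_s(t)\}\dd s .
\end{equation}

\emph{Step 2: bounds on the quadratic form.} Fix $t$ and $z$. Let $K^{(l)}$ be the contribution of scale $l$ to $K_t(z)$, and put
\[
b_l^2=\frac1\pi\sum_{i:\,l_i>l}z_i^2\,d_{l,i}(t)^2\,w_{l,i}.
\]
Each of the three terms of $\Omega_l^{1/2}K^{(l)}$ has the form $P^\top P^*$. Here $P$ has rows $\pi^{-1/2}z_id_{l,i}(t)(\Omega_l^{1/2}\alpha_{k,i})^\top$ and $P^*$ has rows $\pi^{-1/2}\alpha_{k^*,i}^\top$, for some $k,k^*\in\{l,l+1\}$, and the rows are indexed by the $i$ with $l_i>l$. For these indices $w_{l+1,i}\le\delta\pi$. So $\|P\|_F\lesssim b_l$ by Lemma~\ref{le:dec}, and $\|P^*\|\lesssim1$ by Lemma~\ref{le:select}(i). Hence $\|\Omega_l^{1/2}K^{(l)}\|_F\lesssim b_l$, and in the same way $\|K^{(l)}\Omega_l^{1/2}\|_F\lesssim b_l$.

The Cauchy--Schwarz inequality in an eigenbasis of $\Theta$ now shows that $\tilde K^{(l)}=\Omega_l^{1/4}K^{(l)}\Omega_l^{1/4}$ has Frobenius norm $\lesssim b_l$. We can write
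\[
K_t(z)=\Xi\Big(\bigoplus_{l<L}\tilde K^{(l)}\Big)\Xi^\top,\qquad\Xi=\big(\Omega_0^{-1/4},\dots,\Omega_{L-1}^{-1/4}\big),
\]
and $\|\Xi\|\lesssim1$ by~\eqref{eq:Omega}. It follows that
\begin{equation}\label{eq:K}
\|K_t(z)\|\lesssim\max_lb_l\lesssim|z|_\infty,\qquad\|K_t(z)\|_F^2\lesssim\sum_lb_l^2\lesssim|z|^2 .
\end{equation}
The bound on $\max_lb_l$ comes from Lemma~\ref{le:select}(i). The bound on $\sum_lb_l^2$ comes from $|d_{l,i}(t)|\lesssim1$ and $\sum_{l<l_i}w_{l,i}\lesssim\pi$.

If $\1_i$ is the $i$th coordinate vector, then~\eqref{eq:cons} and the geometric growth of the weights give
\[
\|K_t(\1_i)\|_F^2\lesssim\Big(\sum_{l\le l_i}|r_{l,i}(t)|\min(1,w_{l,i}/\pi)\Big)^2\lesssim\sum_{l\le l_i}r_{l,i}(t)^2\min(1,w_{l,i}/\pi)^{3/2}.
\]
Regard $z\mapsto K_t(z)$ as a linear map between Euclidean spaces. By~\eqref{eq:K} its operator norm is $\lesssim1$, and by the last display its squared Frobenius norm is $\lesssim\omega_j(t)$.

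Since $\Psi$ is bounded, the first part of~\eqref{eq:K} allows us to apply~\eqref{eq:chaos} conditionally on $\Psi$. Since $\Psi$ has independent centered coordinates, we can then apply~\eqref{eq:norm}. For $|\theta|\le c$ this gives
\[
\E\exp\{\theta v_s(t)\}\le\E\exp\{C\theta^2\|K_t(\Psi)\|_F^2\}\le\exp\{C\omega_j(t)\},
\]
and~\eqref{eq:jensen} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:signs}]
The sets $\J_j=\B_j\setminus\bigcup_{k<j}\B_k$ partition $\{1,\dots,m\}$. Put
\[
\tilde S_j=\sum_{i\in\J_j}\eps_ia_i^j,\qquad
\tilde\Sigma_j=\sum_{i\in\J_j}a_i^j(a_i^j)^\top,\qquad
D_j=\frac\eta3\tilde\Sigma_j+\eta\pi_j\Sigma .
\]

\emph{Step 1: one stage.} Let $\zeta_i$ be independent variables, independent of the signs, that are uniform on $[-1,1]$ with probability $\eta$ and zero otherwise. A sign plus a uniform variable on $[-1,1]$ is uniform on $[-2,2]$. So Lemma~\ref{le:stage} applies to the $\zeta_i$, which have variance $\eta/3$, and also to the $\eps_i+\zeta_i$.

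Apply it first to the $\zeta_i$, independently of the signs. Add $\tilde S_j$ to both vectors, and then apply it to the $\eps_i+\zeta_i$. We obtain an input $F_j\sim N(0,D_j)$, independent of the signs, and an output $O_j\sim N(0,D_j+\tilde\Sigma_j)$. By the Cauchy--Schwarz inequality, the error $e_j=O_j-F_j-\tilde S_j$ satisfies
\begin{equation}\label{eq:stage}
\E\exp\{\theta e_j(t)\}\le\exp\{C\omega_j(t)\},\qquad|\theta|\le c .
\end{equation}

\emph{Step 2: linking the stages.} The inputs will be drawn from a Gaussian vector that collects part of the earlier outputs. Let $E=\pi_0\Sigma+\sum_jE_j$. Since $\pi_0m\le1$, Lemma~\ref{le:select}(iii) gives $E(t,t)\lesssim L$. For $j\ge1$,
\[
\sum_{i\in\B_{j-1}}y_iy_i^\top\preceq2\sum_{k<j}\tilde\Sigma_k+2E .
\]
Lemma~\ref{le:select}(ii) therefore gives $\pi_j\Sigma=2\pi_{j-1}\Sigma\preceq48\delta^{-1}(\sum_{k<j}\tilde\Sigma_k+E)$. The same bound on $\pi_j\Sigma$ is trivial for $j=0$. That lemma also gives $D_k\preceq\eta(2\pi_k\Sigma+E_k)$. By the choice of $\eta$,
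\[
\sum_{k\le j}D_k\preceq\eta(4\pi_j\Sigma+E)\preceq\frac12\Big(\sum_{k<j}\tilde\Sigma_k+E\Big).
\]
Hence the matrices $\Pi_j=E+\frac12\sum_{k\le j}(\tilde\Sigma_k-D_k)$, with $\Pi_{-1}=E$, satisfy $\Pi_{j-1}\succeq D_j$.

Start from $P_{-1}\sim N(0,E)$, independent of the signs. Given $P_{j-1}\sim N(0,\Pi_{j-1})$, perform the following operations, each with fresh randomness.
\begin{itemize}
\item[(1)] By sampling from the conditional law given the sum, split $P_{j-1}=F_j+P_j^\circ$ into independent normal vectors with covariances $D_j$ and $\Pi_{j-1}-D_j$.
\item[(2)] Draw $O_j$ from its conditional law given $F_j$ and $(\eps_i)_{i\in\J_j}$ in the coupling of Step~1.
\item[(3)] Draw an independent copy $O_j^*$ of $O_j$. Put $P_j=P_j^\circ+(O_j+O_j^*)/2$, and set aside $\hat O_j=(O_j-O_j^*)/2$.
\end{itemize}
By induction, $P_j,\hat O_0,\dots,\hat O_j$ are independent normal vectors, they are independent of the signs not yet used, and $P_j\sim N(0,\Pi_j)$. Moreover, $P_j+\hat O_j=P_{j-1}+\tilde S_j+e_j$. Summing over $j$ gives
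\begin{equation}\label{eq:total}
P_{-1}+\sum_j\tilde S_j+\sum_je_j=P_L+\sum_j\hat O_j\sim N\Big(0,E+\sum_j\tilde\Sigma_j\Big).
\end{equation}

\emph{Step 3: adding the errors.} The purpose of operation (3) is to make the errors behave like independent ones. Fix $t$ and $\theta$, let $\chi_j=\exp\{\theta e_j(t)\}$, and write $\|\cdot\|_r$ for the $L_r$-norm of a random variable. For $f\ge0$, define
\[
\mathcal T_jf(P_{j-1})=\E[\chi_jf(P_j)\mid P_{j-1}],\qquad\bar f(P_j^\circ,O_j)=\E[f(P_j)\mid P_j^\circ,O_j].
\]
The vectors $O_j$ and $(O_j+O_j^*)/\sqrt2$ have the same normal law and correlation $2^{-1/2}$. For correlation $\varrho$, Nelson's theorem~\cite{Nel} states that conditional expectation is a contraction from $L_2$ to $L_{1+\varrho^{-2}}$. Thus, conditionally on $P_j^\circ$, the $L_3$-norm of $\bar f$ is at most the $L_2$-norm of $f(P_j)$. The pair $(\chi_j,O_j)$ is independent of $P_j^\circ$. H\"older's inequality, applied conditionally on $P_j^\circ$, gives
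\[
\|\mathcal T_jf(P_{j-1})\|_2\le\|\chi_j\bar f(P_j^\circ,O_j)\|_2\le\|\chi_j\|_6\,\|f(P_j)\|_2 .
\]
By the Markov property, \eqref{eq:stage} and Lemma~\ref{le:select}(iii), for $|\theta|\le c/6$,
\begin{equation}\label{eq:sum}
\E\exp\Big\{\theta\sum_je_j(t)\Big\}=\E[\mathcal T_0\cdots\mathcal T_L1(P_{-1})]\le\prod_j\|\chi_j\|_6\le e^{CL}.
\end{equation}

\emph{Step 4: conclusion.} Represent the normal vector in~\eqref{eq:total} as $P^*+\sum_j\sum_{i\in\J_j}g_ia_i^j$, where $P^*\sim N(0,E)$ and the standard normal variables $g_i$ are independent. Then $G=\sum_ig_iy_i$ has law $N(0,\Sigma)$, and
\[
G-\sum_i\eps_iy_i=\sum_je_j+P_{-1}-P^*+\sum_j\sum_{i\in\J_j}g_ir_i^j-\sum_j\sum_{i\in\J_j}\eps_ir_i^j .
\]
At each $t$, the last four terms are sub-Gaussian with variance parameter at most $E(t,t)\lesssim L$. The lemma follows from~\eqref{eq:sum} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:lin}]
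Write $\rho=\rho_n(x)$. Let $\Phi^{(k)}$ and $\Phi_n^{(k)}$ be the $k$th derivatives with respect to $\beta$ at $\beta_0$. For any fixed bounded measurable function $f$, the following bounds hold with probability at least $1-Ce^{-x}$:
\begin{gather}
\max_{k\le2}|\Phi_n^{(k)}-\Phi^{(k)}|_\infty+\Big|\frac1n\sum_iU_i\Big|+\sup_t\Big|\int_0^tf\dd(H_n-H)\Big|\le C\sqrt\rho,\label{eq:first}\\
\max_{k\le1}\sup_t\Big|\int_0^t(\Phi_n^{(k)}-\Phi^{(k)})f\dd(H_n-H)\Big|\le C\rho .\label{eq:second}
\end{gather}
Indeed, each term in~\eqref{eq:first} is a centered average of independent processes of uniformly bounded variation. So~\eqref{eq:first} follows from Theorem~\ref{theo:main} and the inequalities of Dudley and Borell, after reversing time for the left continuous processes.

For fixed $t$, the integral in~\eqref{eq:second} is a $V$-statistic of order two whose kernel is bounded and centered in each argument. Its diagonal part is $O(1/n)$. By the exponential inequality for bounded canonical kernels~\cite[Proposition~2.3]{ArG}, the remaining part exceeds $Cu/n$ with probability at most $Ce^{-u}$. Take $u=\log n+x$, and use a union bound over $n$ points between which $H$ increases by $H(\tau)/n$. Between consecutive points, the integral changes by at most a constant times the increment of $H_n+H$. By Bernstein's inequality, all these increments are $O(\rho)$ with the required probability. This proves~\eqref{eq:second}.

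We work on the event where these bounds hold for the finitely many functions $f$ needed below. For small $c$, the function $\Phi_n^{(0)}$ is bounded away from zero there. Uniformly in $t$,
\[
\Phi_n^{(1)}/\Phi_n^{(0)}=\bar z+(\Phi_n^{(1)}-\bar z\,\Phi_n^{(0)})/\Phi+O(\rho).
\]
Since $\Phi^{(1)}=\bar z\Phi$, inequality~\eqref{eq:second} allows us to integrate the second term against $H$ instead of $H_n$. This gives
\[
\nabla\ell_n(\beta_0)=\I\,\frac1n\sum_iU_i+O(\rho).
\]
The third derivatives of $\log\Phi_n$ are bounded, because the covariates are. By~\eqref{eq:first}, it follows that $-\nabla^2\ell_n(\beta)=\I+O(\sqrt\rho+|\beta-\beta_0|)$. By concavity, $\ell_n$ has a unique maximizer, which lies within $O(\sqrt\rho)$ of $\beta_0$. Expanding the score equation gives $\hat\beta_n-\beta_0=n^{-1}\sum_iU_i+O(\rho)$.

Consequently $|\Phi_n(\cdot\,;\hat\beta_n)-\Phi|_\infty=O(\sqrt\rho)$ and, uniformly in $t$,
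\[
\frac1{\Phi_n(\cdot\,;\hat\beta_n)}=\frac1\Phi-\frac{\Phi_n^{(0)}-\Phi}{\Phi^2}-\frac{\bar z^\top(\hat\beta_n-\beta_0)}\Phi+O(\rho).
\]
Integrate against $H_n$, and use~\eqref{eq:first} and~\eqref{eq:second} to replace $H_n$ by $H$ in the second and third terms. We find
\[
\Lambda_n(t)-\Lambda_0(t)=\int_0^t\frac{\mathrm dH_n-\Phi_n^{(0)}\dd\Lambda_0}\Phi-\mu(t)^\top(\hat\beta_n-\beta_0)+O(\rho).
\]
The integral equals $n^{-1}\sum_i\varphi_i(t)$, which proves the lemma.
\end{proof}

\end{document}
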